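\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\s}{\mathbb S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}

\begin{document}

\begin{center}
{\Large\bf Serrin annuli in $\s^2$ and $\R^2$:\\[2mm] Symmetry and Classification}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study annuli $\Omega$ in the round sphere or the Euclidean plane on which $\Delta u+1=0$ has a solution whose Dirichlet and Neumann data are constant on each boundary component.

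In the first part we prove that every such pair $(\Omega,u)$ is either rotationally symmetric, or has dihedral symmetry and is described by a Weierstrass $\wp$-function. Nothing is assumed about the boundary constants, the position of $\Omega$, or the set of maximum points of $u$. In the plane, this answers a question of Cerezo, Fern\'andez and Mira.

In the second part we find all annuli in $\s^2$ that solve Serrin's original problem, with $u=0$ and $|\nabla u|=\alpha$ on the whole boundary. They are the equatorial bands and, for each $m\ge2$, one explicit family of annuli with $m$ lobes. In that family $\alpha$ takes each value of an explicit interval exactly once.
\end{abstract}

\noindent{\bf Key Words:} Serrin's problem, harmonic domains, ring-shaped domains, elliptic functions.

\noindent{\bf MSC2020:} 35N25, 35B06, 37K10, 53A10.

\section{Introduction}

Serrin \cite{Se} proved that a bounded Euclidean domain whose torsion function has constant normal derivative is a ball. His conclusion fails in two natural situations: for spherical domains that are not contained in a hemisphere, and for boundary data that change from one component to another. In dimension two, both failures first occur for annuli.

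Let $\mathbb M_K$ denote $\R^2$ if $K=0$ and $\s^2$ if $K=1$. Let $\Omega\subset\mathbb M_K$ be a bounded domain whose boundary consists of two disjoint smooth Jordan curves $\Gamma_1,\Gamma_2$, with outer conormal $\eta$. We call $(\Omega,u)$ a \emph{Serrin annulus} if $u$ is smooth up to the boundary and
\begin{equation}\label{OEP}
\left\{\begin{array}{ll}
\Delta u+1=0&\text{in }\Omega,\\
u=\delta_j&\text{on }\Gamma_j,\\
\langle\nabla u,\eta\rangle=-\alpha_j&\text{on }\Gamma_j,
\end{array}\right.
\end{equation}
for some real constants $\delta_j,\alpha_j$, $j=1,2$.

In the sphere, Serrin's theorem holds inside a hemisphere by Kumaresan--Prajapat \cite{KP}, and for simply connected domains of $\s^2$ by Espinar--Mazet \cite{EM}. Fall, Minlend and Weth \cite{FMW} found non-rotational annuli by bifurcation from equatorial bands. Espinar and Mar\'in \cite{EMa1,EMa2} proved rotational symmetry for a class of equations that includes $\Delta u+1=0$, assuming that $u$ has infinitely many maximum points. For $\Delta u+2u=0$ with equal data on both components, that assumption was recently removed by Parise and Zhu \cite{PZ}, together with their solution of the critical catenoid conjecture. For the torsion equation, the examples of \cite{FMW} show that it cannot simply be dropped. A theorem that covers all annuli has to describe the non-rotational ones.

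In the plane, non-radial Serrin annuli were obtained by Kamburov--Sciaraffia \cite{KS} and by Agostiniani--Borghini--Mazzieri \cite{ABM}. Cerezo, Fern\'andez and Mira \cite{CFM} showed that every planar Serrin annulus comes from an algebro-geometric potential of the mKdV hierarchy, and so has a finite \emph{spectral genus}. They constructed global families of genus one with dihedral symmetry, and left open whether higher genus occurs. Hauswirth and Mira \cite{HM} settled the corresponding question for unbounded planar bands. There, moving planes supply a line of symmetry from the start. No such symmetry is available for \eqref{OEP}.

In this paper we determine the structure of all Serrin annuli in both geometries, and we list those that solve Serrin's original problem in $\s^2$.

\subsection{Statement of the results and organization of the paper}

We say that $(\Omega,u)$ is
\begin{itemize}
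\item \emph{rotationally symmetric} if it is invariant under all rotations about some point;
\item \emph{$m$-dihedral} if it is invariant under the reflections in $m$ geodesics that meet at one point at equal angles.
\end{itemize}
Two pairs are \emph{congruent} if they differ by an isometry of $\mathbb M_K$. A \emph{vertex} of a curve is a critical point of its geodesic curvature.

\begin{quote}
{\bf Theorem A:} {\it Let $(\Omega,u)$ be a Serrin annulus in $\s^2$ or $\R^2$ that is not rotationally symmetric. Then it is $m$-dihedral for some $m\ge2$, and each $\Gamma_j$ with $\alpha_j\ne0$ has exactly $2m$ vertices. Moreover, if $\Omega$ is conformally covered by a strip, the Schwarzian derivative of the covering map is $-4\wp(z-z_0)$ plus a constant, where $\wp$ is a (possibly degenerate) Weierstrass function.}
\end{quote}

\begin{quote}
{\bf Corollary A.} {\it Every Serrin ring domain in $\R^2$ has spectral genus at most one, in the sense of \cite{CFM}.}
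\end{quote}

We next consider Serrin's original problem in $\s^2$, that is,
\begin{equation}\label{equal}
\delta_1=\delta_2=0,\qquad \alpha_1=\alpha_2=\alpha .
\end{equation}
Here $\alpha=|\Omega|/|\partial\Omega|>0$ by the divergence theorem. For $m\ge2$ we set
\[
\alpha_m^-=\sinh s_m,\qquad \alpha_m^+=\tan\frac{\pi}{2m},
\]
where $s_m$ is the positive root of $m\tanh(ms)\tanh s=1$. For instance, $\alpha_2^-=1/\sqrt2$ and $\alpha_2^+=1$. The number $\alpha_m^+$ is the Neumann constant of a geodesic disk of radius $\pi/m$, and $m$ such disks form a closed necklace along the equator.

\begin{quote}
{\bf Theorem B:} {\it Let $\alpha>0$. Up to congruence, the Serrin annuli in $\s^2$ that satisfy \eqref{equal} are exactly the following:
\begin{enumerate}
\item[(i)] the band $\{|x_3|<\alpha/\sqrt{1+\alpha^2}\}$;
\item[(ii)] one non-rotational annulus $\Omega_{m,\alpha}$ for each $m\ge2$ such that $\alpha_m^-<\alpha<\alpha_m^+$.
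\end{enumerate}
The annulus $\Omega_{m,\alpha}$ is $m$-dihedral and symmetric with respect to the equator. Each of its boundary curves is a graph over the equator with $2m$ vertices.}
\end{quote}

Each interval $(\alpha_m^-,\alpha_m^+)$ is non-empty. The annuli and their torsion functions are written explicitly in Proposition \ref{model}. Theorem B is the counterpart, for Serrin's problem, of the classification of embedded constant mean curvature tori in $\s^3$ by Andrews and Li \cite{AL}. Combined with \cite{EM}, it gives all solutions in $\s^2$ with at most two boundary components. It also gives a sharp rigidity statement.

\begin{quote}
{\bf Corollary B.} {\it A Serrin annulus in $\s^2$ that satisfies \eqref{equal} with $\alpha\ge1$ is an equatorial band. This fails for every $\alpha\in(1/\sqrt2,1)$.}
\end{quote}

In Section \ref{SectSpectral} we prove Theorem A. Each boundary curve defines a reflection on the solutions of a linear system with a spectral parameter $\lambda$. The product of the two reflections is entire in $\lambda$. The main step is to find enough values of $\lambda$ at which this product is a multiple of the identity. Two come from the equation for $u$, and an infinite sequence comes from a winding argument. Jensen's formula then leaves room for only one more zero, which forces genus at most one.

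In Section \ref{SectModel} we construct the model solutions, and solve their period problem with a Schwarz--Christoffel map. Theorem B is proved in Section \ref{SectB}. The Appendix contains the asymptotic estimates.

\subsection{Concluding Remarks}

Several ingredients come from earlier work. The reduction to a harmonic function on a strip is used for the plane in \cite{CFM,HM}. The resulting boundary condition also governs capillary waves on fluid sheets, and the elliptic function of Section \ref{SectModel} is the one behind Kinnersley's waves \cite{Ki}. Boundary reflection matrices and their product go back to Sklyanin \cite{Sk}; see \cite{KSm,HM} for geometric uses of boundary integrability. Deducing a finite-gap property from a count of zeros is classical \cite{Ho,Hi}. What is needed here is an exact count, and this is provided by Lemmas \ref{twozeros} and \ref{manyzeros}.

For unequal boundary data, Theorem A reduces \eqref{OEP} to a problem with finitely many parameters. We do not determine which of those parameters give embedded annuli. Our proof uses a holomorphic quadratic differential and the conformal type of the annulus, so it does not cover general nonlinearities or three or more boundary components.

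\section{Spectral Method: Boundary reflections}\label{SectSpectral}

\subsection{Conformal coordinates}

Let $(\Omega,u)$ be a Serrin annulus. By Kinderlehrer--Nirenberg \cite{KN}, $\partial\Omega$ is analytic and $u$ is analytic up to the boundary. Since $\alpha_1|\Gamma_1|+\alpha_2|\Gamma_2|=|\Omega|$, at least one $\alpha_j$ is non-zero.

Identify $\overline\Omega$ conformally with $\cS/L\Z$, where
\[
\cS=\{z=x+it:\ t_1\le t\le t_2\},\qquad \Gamma_j=\{t=t_j\},\qquad H=t_2-t_1 .
\]
If the metric is $e^{2\omega}|dz|^2$, then $4\omega_{z\bar z}=-Ke^{2\omega}$ and $4u_{z\bar z}=-e^{2\omega}$. Hence $\varphi:=\omega-Ku$ is harmonic, and
\[
v:=\varphi_z,\qquad Q:=u_{zz}-2\omega_zu_z+Ku_z^2
\]
are holomorphic and $L$-periodic.

Along $\Gamma_j$ we write $y=e^\omega$. There $u_x=0$ and $u_t=\beta_jy$, with $\beta_1=\alpha_1$ and $\beta_2=-\alpha_2$. It follows that
\begin{equation}\label{Qbd}
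4Q=(1-K\beta_j^2)y^2+2\beta_jy\,\omega_t\qquad\text{on }\Gamma_j .
\end{equation}
So $Q$ is real on the boundary, and therefore it is a real constant $c$. The geodesic curvature of $\Gamma_j$ is $\pm\omega_t/y$.

Suppose that $c=0$. By \eqref{Qbd}, both $\beta_j$ are non-zero and both $\Gamma_j$ are circles. Let $Y$ generate the rotations that preserve $\Gamma_1$. The harmonic function $Yu$ has zero Cauchy data on $\Gamma_1$, so it vanishes. Then $Y$ is also tangent to $\Gamma_2$, and $(\Omega,u)$ is rotationally symmetric.

From now on $c\neq0$. Set
\[
p_j=\frac{\beta_j}{2c},\qquad r_j=\frac{1+K\beta_j^2}{4c},\qquad q=v'-v^2 .
\]
Then $\omega_{zz}-\omega_z^2=q+Kc$, and this is half the Schwarzian derivative of the covering map. Since $\varphi_x=\omega_x$ and $\varphi_t=\omega_t-K\beta_jy$ on $\Gamma_j$, \eqref{Qbd} gives
\begin{equation}\label{bc}
2\Re v=\frac{y'}{y},\qquad 2p_j\Im v=r_jy-\frac1y\qquad\text{on }\Gamma_j .
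\end{equation}

\subsection{The reflections}

For $\lambda\in\mathbb C$, let $\cV_\lambda$ be the two-dimensional space of holomorphic solutions on $\cS$ of
\[
\Psi'=U\Psi,\qquad U=\begin{pmatrix}-v&1\\-\lambda&v\end{pmatrix}.
\]
The first component $\psi=\Psi_1$ determines $\Psi_2=\psi'+v\psi$, and it solves $\psi''+(q+\lambda)\psi=0$. For a matrix function of $\lambda$ we write $\bar M(\lambda)=\overline{M(\bar\lambda)}$.

Along $\Gamma_j$ define
\[
R_j=\begin{pmatrix}ip_j\lambda&1/y\\-r_j\lambda y&ip_j\lambda\end{pmatrix},\qquad d_j(\lambda)=p_j^2\lambda^2-r_j\lambda .
\]
Entry by entry, \eqref{bc} says that $R_j'=UR_j-R_j\bar U$. Also $R_j\bar R_j=d_jI$ and $\det R_j=-d_j$. Thus, if $\Psi\in\cV_{\bar\lambda}$, then $R_j\overline\Psi$ is the restriction to $\Gamma_j$ of an element $\cR_j\Psi$ of $\cV_\lambda$. The maps $\cR_j$ are antilinear and non-zero. They satisfy $\cR_j^2=d_j$, and they commute with the monodromy $\cM\Psi=\Psi(\cdot+L)$.

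Our main object is the linear map
\[
\cT=\cR_2\cR_1:\cV_\lambda\to\cV_\lambda,\qquad \det\cT=d_1d_2 .
\]
Write $(\cT\Psi)(z)=T(z,\lambda)\Psi(z)$. Let $F(z,z')$ be the propagator of the system from $z'$ to $z$, and put $z_j=\Re z+it_j$. Then
\begin{equation}\label{T}
T(z)=F(z,z_2)\,R_2(z_2)\,\bar F(z_2,z_1)\,\bar R_1(z_1)\,F(z_1,z).
\end{equation}
The matrix $T$ is holomorphic in $z$, entire in $\lambda$, and satisfies $T'=[U,T]$.

For a traceless matrix $X=\left(\begin{smallmatrix}a&\xi\\ b&-a\end{smallmatrix}\right)$, the equation $X'=[U,X]$ is equivalent to
\begin{equation}\label{lax}
a=-\tfrac12\xi'-v\xi,\qquad b=a'-\lambda\xi,\qquad \xi'''+4(q+\lambda)\xi'+2q'\xi=0 .
\end{equation}
In particular, $\cT$ is a multiple of the identity if and only if $T_{12}(\cdot,\lambda)\equiv0$.

\subsection{Counting the zeros}

\begin{lemma}\label{twozeros}
The function $T_{12}(z,\lambda)$ is divisible by $\lambda(\lambda-Kc)$.
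\end{lemma}

\begin{proof}
At $\lambda=0$ the propagators are upper triangular and the $R_j$ are strictly upper triangular. Hence $T(z,0)=0$.

For real $\lambda$, a real function $h$ and $\Psi\in\cV_\lambda$, put $J_h\psi=h\overline{\psi'}-h_{\bar z}\overline\psi$. Then
\begin{equation}\label{J}
\partial_{\bar z}J_h\psi=-\overline{\big(h_{zz}+(q+\lambda)h\big)\psi}.
\end{equation}
Note that $u_{\bar z}=i\beta_jy/2$ on $\Gamma_j$.

If $K=1$, take $\lambda=c$ and $h=e^{-\omega}$. By \eqref{J}, the function $J_h\psi=e^{-\omega}(\overline{\Psi_2}+u_{\bar z}\overline{\Psi_1})$ is holomorphic. It agrees with $(\cR_j\Psi)_1$ on $\Gamma_j$, and therefore on $\cS$, for both $j$. So $\cR_1=\cR_2$ and $\cT=d_1I$.

If $K=0$, take $h_j=e^{-\omega}\big(1-\lambda(u-\delta_j)/c\big)$ and let $\Psi$ depend analytically on $\lambda$. Since $Q=c$, we have $(h_j)_{zz}+(q+\lambda)h_j=O(\lambda^2)$. So the first-order Taylor polynomial of $J_{h_j}\psi$ at $\lambda=0$ is holomorphic in $z$. As $J_{h_j}\psi=(\cR_j\Psi)_1$ on $\Gamma_j$, the same identity holds on $\cS$ up to $O(\lambda^2)$. Finally,
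\[
h_2=\big(1+\lambda(\delta_2-\delta_1)/c\big)h_1+O(\lambda^2).
\]
Hence, up to $O(\lambda^2)$, $\cR_2$ is a multiple of $\cR_1$ and $\cT$ is a multiple of the identity.
\end{proof}

The next lemma is the heart of the proof. It is essential that the sequence starts at $n=2$.

\begin{lemma}\label{manyzeros}
The function $T_{12}$ does not vanish identically. There are distinct negative numbers $\lambda_n\ne Kc$, $n\ge2$, such that $T_{12}(\cdot,\lambda_n)\equiv0$ and
\[
2H\sqrt{|\lambda_n|}\le n\pi+o(1)\qquad\text{as }n\to\infty .
\]
\end{lemma}

\begin{proof}
Let $\lambda$ be real. We have $\det\cM=1$. The trace of $\cM$ is real, because $\cM$ commutes with the antilinear map $\cR_1$, which is invertible for all but finitely many $\lambda$. By Lemma \ref{asym}(c), $\operatorname{tr}\cM>2$ when $\lambda$ is very negative. Let $(-\infty,\lambda_*)$ be the maximal interval on which this holds. There $\cM$ has eigenvalues $e^{\pm\ell L}$ with $\ell>0$, and
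\[
\ell=\sqrt{|\lambda|}+o(1)\qquad\text{as }\lambda\to-\infty .
\]
Choose eigenvectors $\Psi^\pm$, continuous in $\lambda$, whose first components satisfy $\psi_+'\psi_--\psi_+\psi_-'=1$.

Each $\cR_j$ preserves both eigenlines. Since $\cR_j\ne0$ and $\cR_j^2=d_j$, this forces $d_j>0$. Now $d_j(0)=0$ and $d_j(Kc)=-K/4$. So $\lambda_*\le0$, the interval does not contain $Kc$, and $\ell\to0$ as $\lambda\to\lambda_*$.

Using $\det R_j=-d_j$, we can write
\[
\cR_j\Psi^\pm=\pm\sqrt{d_j}\,e^{\mp i\chi_j}\Psi^\pm
\]
for some angles $\chi_j(\lambda)$. The eigenvalues of $\cT$ on $\Psi^\pm$ are $\sqrt{d_1d_2}\,e^{\mp i\Theta}$, where $\Theta=\chi_2-\chi_1$. Therefore
\begin{equation}\label{scalar}
T_{12}(\cdot,\lambda)\equiv0\iff\Theta(\lambda)\in\pi\Z .
\end{equation}
The first row of $R_j$ gives
\begin{equation}\label{row}
\Psi_2^\pm/y=ip_j\lambda\,\psi_\pm\pm\sqrt{d_j}\,e^{\pm i\chi_j}\,\overline{\psi_\pm}\qquad\text{on }\Gamma_j .
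\end{equation}
In particular, $\psi_\pm$ do not vanish on the boundary.

We locate $\Theta$ by means of the function
\[
V=\psi_+\Psi_2^+\quad\text{if }c>0,\qquad\qquad V=\psi_+/\psi_-\quad\text{if }c<0 .
\]
In both cases $V(z+L)=e^{2\ell L}V(z)$.

\begin{quote}
{\bf Claim:} {\it $\Re(e^{-i\chi_j}V)>0$ on $\Gamma_j$, and $V$ has no zeros or poles in $\cS$.}
\end{quote}

If $c>0$, then $r_j>0$ and $d_j>p_j^2\lambda^2$. By \eqref{row}, $V/y=\sqrt{d_j}\,e^{i\chi_j}|\psi_+|^2+ip_j\lambda\psi_+^2$. This proves the first assertion in the stronger form
\begin{equation}\label{confine}
|\arg(e^{-i\chi_j}V)|\le\arcsin\sqrt{\frac{p_j^2|\lambda|}{p_j^2|\lambda|+r_j}}<\frac\pi2 .
\end{equation}
If $c<0$, we insert \eqref{row} in the Wronskian and obtain
\[
1=2y\sqrt{d_j}\,\Re\big(e^{-i\chi_j}\psi_+\overline{\psi_-}\big),
\]
which again gives the first assertion.

Thus the two factors that define $V$ never vanish on the boundary. By the argument principle, their number of zeros in $\cS/L\Z$ does not depend on $\lambda$. By Lemma \ref{asym}(c), this number is zero for very negative $\lambda$. The Claim follows.

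We may therefore choose a branch of $\arg V$ that is continuous in $(z,\lambda)$. We then choose the real numbers $\chi_j$ so that $|\arg V-\chi_j|<\pi/2$ on $\Gamma_j$. This makes $\Theta$ a continuous real function on $(-\infty,\lambda_*)$. The mean of $\partial_t\arg V=\partial_x\log|V|$ over a period is $2\ell$. Hence
\begin{equation}\label{mean}
\Theta-2H\ell=\frac1L\int_{\Gamma_1}(\arg V-\chi_1)\,dx-\frac1L\int_{\Gamma_2}(\arg V-\chi_2)\,dx .
\end{equation}
In particular $|\Theta-2H\ell|<\pi$, and $\Theta\to+\infty$ as $\lambda\to-\infty$. By \eqref{scalar}, $T_{12}\not\equiv0$.

Suppose $c>0$. The bound in \eqref{confine} stays away from $\pi/2$ when $\lambda$ is bounded. So \eqref{mean} gives $\Theta<\pi$ near $\lambda_*$. For each $n\ge2$ there is thus a $\lambda_n$ with $\Theta(\lambda_n)=(n-1)\pi$. It satisfies $2H\ell(\lambda_n)<n\pi$, and $\lambda_n\to-\infty$. This proves the lemma in this case.

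Suppose $c<0$. We have $\Theta<2\pi$ near $\lambda_*$, so for each $n\ge2$ there is a $\lambda_n$ with $\Theta(\lambda_n)=n\pi$. It remains to see that \eqref{mean} tends to $0$ as $\lambda\to-\infty$.

By \eqref{bc}, $p_j\Im v<0$ on $\Gamma_j$. Since $v$ has the same mean on both boundary lines, $p_1p_2>0$. By Lemma \ref{asym}(c), $1/(\psi_+\psi_-)=2\sqrt{|\lambda|}+o(1)$, so $\arg V=2\arg\psi_++o(1)$ modulo $2\pi$. Dividing \eqref{row} by $\lambda\psi_+$ gives $e^{i\chi_j}\overline{\psi_+}/\psi_+\to i\operatorname{sgn}p_j$ uniformly on $\Gamma_j$. Hence $\arg V-\chi_j\to-\frac\pi2\operatorname{sgn}p_j$, and the two terms in \eqref{mean} cancel in the limit.
\end{proof}

\begin{proposition}\label{killing}
There are a holomorphic function $\gamma$ on $\cS/L\Z$, real constants $C$ and $\tau$, and entire functions $T_0,T_1$ that are real on $\R$, such that
\[
T=T_0(\lambda)I+iT_1(\lambda)X,\qquad X=\begin{pmatrix}a&\xi\\ b&-a\end{pmatrix},\qquad \xi=\lambda-\gamma,\quad a=i\tau-\lambda v,
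\]
where $X$ solves \eqref{lax}. Moreover:
\begin{enumerate}
\item[(i)] $\gamma=q/2-C$ and $\gamma'/2+v\gamma=i\tau$.
\item[(ii)] $P(\lambda):=\det X$ is a monic real cubic, independent of $z$, and $\gamma'^2=-4P(\gamma)$.
\item[(iii)] On $\Gamma_j$, for real $\lambda$,
\begin{equation}\label{reality}
\Re v=p_jy\Im\gamma,\qquad b=-\lambda y\,\big(2p_j\Im a+r_jy\,\overline\xi\big).
\end{equation}
\item[(iv)] If $\gamma$ is not constant, then $T_1$ is a non-zero multiple of
\[
\Pi(\lambda)=\lambda(\lambda-Kc)\prod_{n\ge2}(1-\lambda/\lambda_n).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $z$ with $T_{12}(z,\cdot)\not\equiv0$. For a large integer $N$, let $G_N$ be the geometric mean of $|T_{12}(z,\cdot)|$ over the circle $|\lambda|=(\pi N/2H)^2$. Lemma \ref{asym}(a) gives $G_N=O(N^3e^{2N})$.

Suppose that $T_{12}(z,\cdot)$ has two zeros, counted with multiplicity, besides those given by Lemmas \ref{twozeros} and \ref{manyzeros}. We have $2H\sqrt{|\lambda_n|}\le\pi(n+\frac12)$ for large $n$. So the formulas of Jensen and Stirling give
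\[
G_N\ge c_1N^8\prod_{n=2}^N\frac{N^2}{(n+\frac12)^2}\ge c_2N^4e^{2N}
\]
with $c_1,c_2>0$. This is a contradiction, so there is at most one further zero.

The order of $T_{12}(z,\cdot)$ is at most $1/2$. By Hadamard's theorem,
\[
T_{12}=\Pi(\lambda)\big(f_1(z)\lambda+f_0(z)\big)
\]
with $f_0,f_1$ holomorphic and $L$-periodic. The bracket solves the third equation in \eqref{lax}. Its leading coefficient in $\lambda$ is therefore a non-zero constant $c_0$. If $f_1=0$, we move one factor $\lambda$ from $\Pi$ into the bracket and take $\gamma=0$. In either case $T_{12}=c_0\Pi\,(\lambda-\gamma)$.

Hence $T=T_0I+c_0\Pi X$, where $T_0=\frac12\operatorname{tr}\cT$ and $X$ is the solution of \eqref{lax} with $\xi=\lambda-\gamma$. The coefficient of $\lambda$ in the third equation gives $\gamma=q/2-C$ with $C\in\mathbb C$. The first two equations give
\[
a=a_0-\lambda v,\qquad b=a_0'-\lambda(\lambda-\gamma+v'),\qquad a_0:=\gamma'/2+v\gamma .
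\]

Let $\lambda$ be real. The map $\cR_1\cR_2$ is the adjugate of $\cT$, so its matrix is $T_0I-c_0\Pi X$. Also $\cR_j\cT=(\cR_1\cR_2)\cR_j$ for $j=1,2$. It follows that $T_0$ is real and that $\bar c_0R_j\bar X=-c_0XR_j$ on $\Gamma_j$. Take $j$ with $p_j\ne0$ and compare the coefficients of $\lambda^2$ in the $(1,2)$ entry. This gives $\bar c_0=-c_0$. So $c_0\Pi=iT_1$ with $T_1$ real, and
\begin{equation}\label{commute}
R_j\bar X=XR_j\qquad\text{on }\Gamma_j,\quad j=1,2 .
\end{equation}

The $(1,1)$ entry of \eqref{commute} is the second identity in \eqref{reality}. At $\lambda=0$ it shows that $a_0$ is constant. The $(1,2)$ entry reads $\Re a=p_j\lambda y\Im\xi$. It gives $a_0=i\tau$ with $\tau$ real, and the first identity in \eqref{reality}. When $p_j\neq0$, \eqref{bc} yields $p_jy\Im q=2\Re v$ on $\Gamma_j$. Comparing with \eqref{reality}, we see that $C$ is real.

Finally, $\det X=-a^2-\xi b$ is a monic cubic. It is independent of $z$ because $X'=[U,X]$, and it is real by \eqref{commute}. At $\lambda=\gamma(z)$ we have $\xi=0$ and $a=\gamma'/2$, which gives (ii).
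\end{proof}

\subsection{Proof of Theorem A}

We may assume $c\ne0$. Fix $j$ with $\alpha_j\ne0$. By \eqref{bc} and \eqref{reality},
\begin{equation}\label{yprime}
y'=2p_jy^2\Im\gamma\qquad\text{on }\Gamma_j .
\end{equation}
The function $u$ solves $4u_{z\bar z}=-e^{2\varphi+2Ku}$, with Cauchy data $u=\delta_j$ and $u_t=\beta_je^{\varphi+K\delta_j}$ on $\Gamma_j$. By Cauchy--Kovalevskaya uniqueness, every map $x\mapsto\pm x+x_0$ that preserves $\varphi$ also preserves $u$ and $\omega$. It is then an isometry of $\Omega$, and so it extends to an isometry of $\mathbb M_K$.

Suppose that $\Im\gamma$ is constant on $\Gamma_j$. Since $y$ is periodic, \eqref{yprime} shows that $y$ is constant. By \eqref{bc}, $v$ is then an imaginary constant. So $\varphi_x\equiv0$ and $(\Omega,u)$ is rotationally symmetric, contrary to our hypothesis.

Thus $\gamma$ is not constant. By Proposition \ref{killing}(ii), $\gamma=\text{const}-\wp(z-z_0)$, where $\wp$ has real invariants and may be degenerate. The Schwarzian derivative is $2(q+Kc)=4\gamma+\text{const}$, as stated.

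Translate so that $\Re z_0=0$. Let $L_0$ be the least positive period of $\wp$, and write $L=mL_0$. The value $\wp(\zeta)$ is real exactly when $\zeta+\bar\zeta$ or $\zeta-\bar\zeta$ is a period. Hence $\gamma$ is real on the lines $x\in\frac12L_0\Z$. As $\Im\gamma\not\equiv0$ on $\Gamma_j$, it has no other zeros there. By \eqref{yprime}, $y$ has exactly $2m$ critical points on $\Gamma_j$.

By \eqref{Qbd}, the curvature of $\Gamma_j$ is $\pm(4cy^{-2}-1+K\beta_j^2)/2\beta_j$. So $\Gamma_j$ has exactly $2m$ vertices. The four-vertex theorem holds for Jordan curves in $\R^2$, and in $\s^2$ by stereographic projection. Therefore $m\ge2$.

On the lines $x\in\frac12L_0\Z$, $\gamma$ is real and $\gamma'$ is imaginary. So $\varphi_x=2\Re v=0$ there, by Proposition \ref{killing}(i). The harmonic function $\varphi$ is thus even across each of these lines. The corresponding isometries of $\mathbb M_K$ are reflections in geodesics, and they generate a dihedral group of order $2m$. \qed

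\begin{proof}[Proof of Corollary A]
Radial annuli have genus zero. Otherwise, Proposition \ref{killing}(i) gives $v''-2v^3=4Cv+4i\tau$. For $K=0$ we have $v=g''/2g'$, where $g$ is the covering map. In \cite{CFM} the strip is vertical, so the potential is $\tilde v(\zeta)=iv(i\zeta)$. It satisfies $\tilde v''-2\tilde v^3=4\tau-4C\tilde v$, which is the stationary mKdV equation that defines level one in \cite{CFM}.
\end{proof}

\section{Model Solutions}\label{SectModel}

Fix $1<e_1<e_2$ and set
\[
P(\lambda)=\lambda(\lambda-e_1)(\lambda-e_2),\qquad \mu=\sqrt{P(1)} .
\]
With the Jacobi function $\operatorname{dn}$ of modulus $\sqrt{1-e_1/e_2}$, define
\begin{equation}\label{gamma}
\gamma(z)=e_2\operatorname{dn}^2(\sqrt{e_2}\,z),\qquad \sigma(z)=\int_0^z\frac{2\mu\,d\zeta}{\gamma(\zeta)-1}.
\end{equation}
The integral is taken along the real axis and then vertically.

We recall the standard properties of $\gamma$. It is even and solves $\gamma'^2=-4P(\gamma)$. Its period lattice is a rectangular lattice $L_0\Z+2it_*\Z$. It has a double pole at $it_*$ and a double zero at $\zeta_0=L_0/2+it_*$. It maps $\R$ onto $[e_1,e_2]$. As $t$ goes from $0$ to $t_*$, $\gamma(it)$ increases from $e_2$ to $\infty$, while $\gamma(L_0/2+it)$ decreases from $e_1$ to $0$. Consequently
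\[
\Lambda(t):=\gamma(\zeta_0-2it)
\]
increases from $0$ to $e_1$ on $[0,t_*/2]$, and has negative derivative on $(t_*/2,t_*)$.

Two integrals govern the construction:
\[
\vartheta:=\sigma(L_0/2)=\int_{e_1}^{e_2}\frac{\mu\,d\lambda}{(\lambda-1)\sqrt{|P(\lambda)|}},\qquad
\mathcal I(s):=\mathrm{p.v.}\!\int_0^{s}\frac{\mu\,d\lambda}{(\lambda-1)\sqrt{P(\lambda)}}\quad(1<s\le e_1).
\]

\subsection{An addition formula}

Let $z=x+it$ with $0<t<t_*$ and $x\notin\frac12L_0\Z$. Then $\gamma=\gamma(z)$ is not real. So there are unique real numbers $A,B$, depending on $z$, such that
\begin{equation}\label{N}
N(\lambda):=\lambda(A\lambda+B)\qquad\text{satisfies}\qquad N(\gamma)=-\tfrac i2\gamma' .
\end{equation}

\begin{lemma}\label{abel}
With $\Lambda=\Lambda(t)$, we have $A<0$, $4N(\Lambda)=\Lambda'(t)$, and
\begin{equation}\label{factor}
N(\lambda)^2-P(\lambda)=A^2\lambda(\lambda-\Lambda)(\lambda-\gamma)(\lambda-\bar\gamma).
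\end{equation}
If moreover $t\le t_*/2$ and $\Lambda>1$, then
\begin{equation}\label{height}
N(1)=\mu\tanh\big(\Im\sigma-\tfrac12\mathcal I(\Lambda)\big).
\end{equation}
\end{lemma}

We will use three consequences of \eqref{factor}. They follow from the coefficients of $\lambda$ and $\lambda^3$ and from the value at $\lambda=1$, and they hold for any monic cubic $P$ with $P(0)=0$:
\begin{equation}\label{three}
\begin{gathered}
A^2\Lambda|\gamma|^2=P'(0),\qquad \Re\gamma=\frac\Lambda2+\frac1{2A^2}-\frac{N(\Lambda)}{A\Lambda},\\
P(1)-N(1)^2=A^2(\Lambda-1)|\gamma-1|^2 .
\end{gathered}
\end{equation}

\begin{proof}
The polynomial $f=N^2-P$ vanishes at $0$, $\gamma$ and $\bar\gamma$. If $A=0$, all its roots are real, so $A\ne0$. For fixed $x$ we have $A\sim-1/(2t\gamma(x))$ as $t\to0^+$. Hence $A<0$.

The elliptic function $\zeta\mapsto N(\gamma(\zeta))+\frac i2\gamma'(\zeta)$ has a single pole, of order four, at $it_*$. It vanishes at $z$, $-\bar z$ and $\zeta_0$. By Abel's theorem, its fourth zero is $\zeta_0-2it$. This gives $4N(\Lambda)=\Lambda'(t)$ and $f(\Lambda)=0$, and \eqref{factor} follows.

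Now let $t$ vary in $(0,t_*/2)$ with $x$ fixed, and denote $\partial_t$ by a dot. Each root $s\in\{\gamma,\bar\gamma,\Lambda\}$ of $f$ satisfies $\dot s/N(s)=-2\dot N(s)/f'(s)$. The residues of $\dot N(\lambda)/\big((\lambda-1)f(\lambda)\big)$ add up to zero, and there is no pole at $0$. Therefore
\[
\sum_s\frac{\dot s}{(s-1)N(s)}=\frac{2\dot N(1)}{N(1)^2-\mu^2}.
\]
Since $\dot\gamma=-2N(\gamma)$ and $\dot\Lambda=4N(\Lambda)=4\sqrt{P(\Lambda)}$, this can be written as
\[
\partial_t\left(\frac12\log\left|\frac{\mu+N(1)}{\mu-N(1)}\right|-\Im\sigma\right)=-\frac{\mu\,\dot\Lambda}{2(\Lambda-1)\sqrt{P(\Lambda)}} .
\]
By \eqref{three}, $|N(1)|\to\infty$ as $t\to0^+$, so the bracket tends to $0$. Also by \eqref{three}, $\mu^2-N(1)^2$ vanishes only where $\Lambda=1$. This zero is simple, and $\mu^2-N(1)^2>0$ afterwards. Integrating in the principal value sense gives \eqref{height}.
\end{proof}

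We also record a formula that follows directly from \eqref{gamma} and \eqref{N}. For any $\sigma_0\in\R$,
\begin{equation}\label{ut}
\partial_t\log\frac{|\gamma|}{|\gamma-1|\cosh(\Im\sigma-\sigma_0)}
=2A+2\big(N(1)-\mu\tanh(\Im\sigma-\sigma_0)\big)\Re\frac1{\gamma-1}.
\end{equation}

\subsection{The period problem}

\begin{lemma}\label{period}
The function $\mathcal I$ has exactly one zero $\Lambda_0$ in $(1,e_1]$. For each $m\ge2$, the map
\[
(e_1,e_2)\longmapsto\alpha=(\Lambda_0-1)^{-1/2}
\]
is a bijection from the set of pairs with $\vartheta=\pi/m$ onto the non-empty interval $(\alpha_m^-,\alpha_m^+)$.
\end{lemma}

\begin{proof}
On the upper half-plane consider the Schwarz--Christoffel map
\[
S(\lambda)=i\pi+\int_0^\lambda\frac{\mu\,ds}{(s-1)\sqrt{P(s)}},
\]
where $\sqrt P>0$ on $(0,e_1)$. Following its boundary values, we see that $S$ is a conformal map onto the polygon
\[
D(\vartheta,\rho)=\{\Re S<0,\ 0<\Im S<\pi\}\cup\{\Re S<\rho,\ 0<\Im S<\vartheta\},
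\]
where $0<\vartheta<\pi$ and
\[
\rho=\int_{e_2}^\infty\frac{\mu\,d\lambda}{(\lambda-1)\sqrt{|P(\lambda)|}}>0 .
\]
This is a half-strip with a rectangle of depth $\rho$ attached to its end. The points $0,1,e_1,e_2,\infty$ are sent to $i\pi,-\infty,\rho,\rho+i\vartheta,i\vartheta$. On $(1,e_1]$ we have $S=\mathcal I$. Hence $\Lambda_0=S^{-1}(0)$ is the only zero of $\mathcal I$.

Conversely, take any $(\vartheta,\rho)\in(0,\pi)\times(0,\infty)$. The conformal map onto $D(\vartheta,\rho)$ that sends $0,1,\infty$ to $i\pi,-\infty,i\vartheta$ has the above form, because the width $\pi$ fixes the constant $\mu$. So $(e_1,e_2)\mapsto(\vartheta,\rho)$ is a bijection.

Fix $\vartheta=\pi/m$. Let $E(\rho)$ be the least Dirichlet energy of a function on $D(\vartheta,\rho)$ that equals $1$ on the ray $\Im S=\pi$ and $0$ on the three outer sides of the rectangle. A minimizer, extended by zero, is admissible for every larger $\rho$, and it is not harmonic there. So $E$ is strictly decreasing in $\rho$. By conformal invariance, $E$ is the capacity of the pair $[0,1]$, $[\Lambda_0,\infty)$ in the half-plane, which is strictly decreasing in $\Lambda_0$. Therefore $\Lambda_0$ is strictly increasing in $\rho$.

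The polygons are Jordan domains of the Riemann sphere. When the boundary curves of such domains converge uniformly, so do their normalized Riemann maps (Rad\'o's theorem \cite[Theorem 2.11]{Po}). Hence $\Lambda_0$ is continuous on $0\le\rho<\infty$. For the half-strip $\rho=0$, the inverse map is $\lambda=(\cosh S+1)/(\cosh S-\cos\vartheta)$. This gives $\Lambda_0=1/\sin^2(\vartheta/2)$, that is, $\alpha=\alpha_m^+$.

It remains to let $\rho\to\infty$. The measure $\mu\,d\lambda/\big((\lambda-1)\sqrt{(\lambda-e_1)(e_2-\lambda)}\big)$ on $(e_1,e_2)$ has mass $\pi$, and $\vartheta$ is the integral of $\lambda^{-1/2}$ against it. So $e_1<m^2<e_2$. It follows that
\[
\rho\le\frac{m\sqrt{e_2-1}}{\sqrt{e_2-e_1}}\int_{e_2}^\infty\frac{d\lambda}{(\lambda-1)\sqrt{\lambda-e_2}}=\frac{m\pi}{\sqrt{e_2-e_1}} .
\]
Thus $e_1,e_2\to m^2$, and $\mathcal I(s)$ converges on $(1,m^2)$ to the strictly increasing function
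\[
\frac2m\operatorname{artanh}\frac{\sqrt s}{m}-2\operatorname{arcoth}\sqrt s .
\]
Its zero is $\coth^2s_m$. Hence $\alpha\to\sinh s_m=\alpha_m^-$.
\end{proof}

\subsection{The annuli $\Omega_{m,\alpha}$}

\begin{proposition}\label{model}
Let $m\ge2$ and $\alpha\in(\alpha_m^-,\alpha_m^+)$. Take $(e_1,e_2)$ as in Lemma \ref{period}, and let $t_0\in(0,t_*/2]$ satisfy $\Lambda(t_0)=\Lambda_0=1+\alpha^{-2}$. Then
\[
z\longmapsto\frac{(\cos\Re\sigma,\ \sin\Re\sigma,\ \sinh\Im\sigma)}{\cosh\Im\sigma}
\]
embeds $\{|t|\le t_0\}/mL_0\Z$ onto the closure of an annulus $\Omega_{m,\alpha}\subset\s^2$. The function
\[
u=\log\left(\mu\sqrt{\frac{1+\alpha^2}{e_1e_2}}\ \frac{|\gamma|}{|\gamma-1|\cosh\Im\sigma}\right)
\]
solves \eqref{OEP}--\eqref{equal} on $\Omega_{m,\alpha}$. This annulus has the properties listed in Theorem B.
\end{proposition}

\begin{proof}
All the data are symmetric under $z\mapsto\bar z$, so we work on the line $t=t_0$. Since $\alpha<1$, we have $\Lambda_0>2$. Since $A<0\le N(\Lambda_0)$, \eqref{three} gives $\Re\gamma\ge\Lambda_0/2>1$ on this line. By the minimum principle, $\Re\gamma>1$ on the whole strip $|t|\le t_0$.

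So $\sigma$ is holomorphic there, with $\Re\sigma'>0$. The strip is convex, and hence $\sigma$ is injective. Also $\sigma(z+L_0)=\sigma(z)+2\pi/m$. Thus the map is an embedding, and the boundary curves are graphs over the equator. The induced metric has $e^\omega=|\sigma'|/\cosh\Im\sigma$. The identities $\sigma(\bar z)=\overline{\sigma(z)}$ and $\sigma(-z)=-\sigma(z)$ give the symmetries.

The function $u-\omega$ is harmonic, so $\Delta u=-1$. On $t=t_0$, \eqref{height} gives $N(1)=\mu\tanh\Im\sigma$. Then \eqref{three} yields
\[
\frac{\mu}{|\gamma-1|\cosh\Im\sigma}=\frac{|A|}{\alpha},\qquad |A|\,|\gamma|=\alpha\sqrt{\frac{e_1e_2}{1+\alpha^2}} .
\]
Hence $u=0$ and $e^\omega=2|A|/\alpha$ on this line. By \eqref{ut}, $u_t=2A=-\alpha e^\omega$. So $u$ solves \eqref{OEP}--\eqref{equal}.

Finally, on $t=t_0$ we have $\omega_x=-\Re(\gamma'/\gamma)=2A\Im\gamma$, which has exactly $2m$ zeros per period $mL_0$. Rotations of the annulus would act by translations in $x$, so it is not rotationally symmetric. In particular $c\ne0$, and \eqref{Qbd} shows that each boundary curve has $2m$ vertices.
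\end{proof}

\section{Proof of Theorem B}\label{SectB}

The annuli $\Omega_{m,\alpha}$ exist by Proposition \ref{model}. For different $m$ they have different numbers of vertices. We must show that there are no other solutions besides the bands.

Let $(\Omega,u)$ satisfy \eqref{OEP}--\eqref{equal} in $\s^2$. Suppose first that it is rotationally symmetric. Write $x_3=\tanh s$, so that $\Omega=\{s_-<s<s_+\}$ and $u_s=k-\tanh s$ for a constant $k$. The Neumann data are equal exactly when $k=\tanh\frac{s_-+s_+}2$. The Dirichlet data are equal exactly when $k$ is the mean of $\tanh$ over $[s_-,s_+]$. These two values agree only if $s_-=-s_+$. Then $\alpha=\sinh s_+$, which is case (i).

Suppose now that $(\Omega,u)$ is not rotationally symmetric. We use Section \ref{SectSpectral}, where $c\neq0$, $\gamma$ is not constant, and $L=mL_0$ with $m\ge2$. We saw in the proof of Lemma \ref{manyzeros} that $c<0$ implies $p_1p_2>0$. Here $p_1p_2<0$, so $c>0$. Rescale $z$ so that $c=1$. Then
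\[
p_1=-p_2=\frac\alpha2,\qquad r_1=r_2=r,\qquad d_1=d_2=\frac{\alpha^2}4\lambda(\lambda-\Lambda),\qquad \Lambda:=1+\alpha^{-2}.
\]

\begin{quote}
{\bf Claim A:} {\it $\tau=0$ and $T_0'(0)=-r$.}
\end{quote}

\begin{proof}[Proof of Claim A]
We evaluate \eqref{T} at $z=z_2$, and write $y_j=y(z_j)$. At $\lambda=0$ the matrix $F(z_2,z_1)$ is upper triangular, with diagonal $(f,1/f)$, where $f=\exp(-\int_{z_1}^{z_2}v\,dz)$. Since $\varphi=\omega$ on the boundary, $|f|^2=y_1/y_2$.

Apply the factors of \eqref{T} in turn to the vector $(1,0)$. After $\bar R_1$, the vector is $O(\lambda)$ and its second entry is $-r\lambda y_1/f+O(\lambda^2)$. After $\bar F$, the second entry is $-r\lambda y_2+O(\lambda^2)$. After $R_2$, the vector is $(-r\lambda,0)+O(\lambda^2)$.

So $\partial_\lambda T|_{\lambda=0}$ has the eigenvalue $-r$. Its determinant is $r^2$, and hence both eigenvalues equal $-r$. By Proposition \ref{killing}, these eigenvalues are $T_0'(0)\pm\tau T_1'(0)$, and $T_1'(0)\ne0$. The claim follows.
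\end{proof}

Consequently $P(0)=0$ and $\gamma'=-2v\gamma$. So $\gamma$ has no zeros in $\cS$, and $\varphi=-\log|\gamma|+\text{const}$.

At each point of $\Gamma_j$ define a polynomial $N$ by $iN=a+ip_j\lambda y\,\xi$. By the first identity in \eqref{reality}, it has real coefficients. It has the form \eqref{N}, with
\[
A=p_jy,\qquad N(\gamma)=i\gamma v=-\tfrac i2\gamma' .
\]
Substituting $a=i(N-A\lambda\xi)$ and the second identity of \eqref{reality} in $P=-a^2-\xi b$, we obtain
\begin{equation}\label{PN}
P=N^2-d_jy^2|\xi|^2\qquad\text{for real }\lambda .
\end{equation}
This is \eqref{factor}. Hence \eqref{three} holds on both boundary components. In particular $P'(0)>0$. Evaluating \eqref{PN} at a point where $\gamma$ is not real, we also get $P>0$ on $(0,\Lambda)$.

\begin{quote}
{\bf Claim B:} {\it $A\,N(\Lambda)\le0$ on both boundary components. Moreover, $P=\lambda(\lambda-e_1)(\lambda-e_2)$ with $\Lambda\le e_1\le e_2$.}
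\end{quote}

\begin{proof}[Proof of Claim B]
Taking determinants gives $T_0^2=d_1d_2+T_1^2P$, which is positive on $(0,\Lambda)$. Since $T_0(0)=0$ and $T_0'(0)<0$, it follows that $T_0(\Lambda)\le0$.

By Lemma \ref{asym}(b), $T_1>0$ for large $\lambda$. By Proposition \ref{killing}(iv), $T_1$ has no zeros in $(1,\infty)$. So $T_1(\Lambda)>0$.

At $\lambda=\Lambda$ we have $\cR_j^2=0$. Therefore $\cT\cR_1=0$ and $(\cR_1\cR_2)\cR_2=0$. The $(1,2)$ entries of these identities read
\[
T_0-T_1N=0\ \text{ on }\Gamma_1,\qquad T_0+T_1N=0\ \text{ on }\Gamma_2 .
\]
Since $p_1>0>p_2$, the first assertion follows.

As a consequence, $N$ has a zero in $[\Lambda,\infty)$, and $P\le0$ at that point by \eqref{PN}. So all roots of $P$ are real, and one of them is at least $\Lambda$. The product of the non-zero roots is $P'(0)>0$, and there are no roots in $(0,\Lambda)$. This proves the second assertion.
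\end{proof}

\begin{quote}
{\bf Claim C:} {\it We have $e_1<e_2$. After a translation of $z$, $\gamma$ is given by \eqref{gamma}, and $\cS=\{|t|\le t_0\}$ with $t_0\le t_*/2$ and $\Lambda(t_0)=\Lambda$.}
\end{quote}

\begin{proof}[Proof of Claim C]
Recall that $\gamma$ is a non-constant solution of $\gamma'^2=-4P(\gamma)$ without poles in $\cS$. If $e_1<e_2$, then after a translation it is given by \eqref{gamma}, and $\cS\subset\{|t|<t_*\}$. If $e_1=e_2$, then after a translation it is $-e_2\cot^2(\sqrt{e_2}\,z)$, and $\cS$ does not meet the real axis. In both cases $\gamma(it)$ is real and at least $e_2$.

At the points $it_1$ and $it_2$, \eqref{three} and Claim B give the same quadratic equation
\[
\gamma=\frac\Lambda2+\frac{\Lambda\gamma^2}{2e_1e_2}+\gamma\sqrt{\frac{P(\Lambda)}{\Lambda e_1e_2}} .
\]
The product of its roots is $e_1e_2$, so it cannot have two distinct roots in $[e_2,\infty)$. Hence $\gamma(it_1)=\gamma(it_2)$.

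This is impossible if $e_1=e_2$, because $\gamma(it)$ is then strictly monotone on $[t_1,t_2]$. So $e_1<e_2$ and $t_2=-t_1=:t_0$. On $\Gamma_2$, our polynomial $N$ is the one in Lemma \ref{abel}. Therefore $\Lambda(t_0)=\Lambda$ and $\Lambda'(t_0)=4N(\Lambda)\ge0$, which gives $t_0\le t_*/2$.
\end{proof}

It remains to identify the embedding. Take $\lambda=1$ and $h=e^{-\omega}$. By the proof of Lemma \ref{twozeros}, $\cR_1$ acts on first components as $J_h$, and $J_h^2=d_1(1)=-1/4$. The eigenvalues of $X$ on $\cV_1$ are $\pm i\mu$. Let $\phi_+$ be the first component of an eigenvector for $i\mu$. By \eqref{commute}, $\phi_-=2J_h\phi_+$ is the first component of an eigenvector for $-i\mu$. Then
\[
h\,\overline{(\phi_+'\phi_--\phi_+\phi_-')}=\overline{\phi_-}\,J_h\phi_+-\overline{\phi_+}\,J_h\phi_-=\tfrac12\big(|\phi_+|^2+|\phi_-|^2\big).
\]
So $G=\phi_+/\phi_-$ satisfies $e^\omega=2|G'|/(1+|G|^2)$. Thus, up to an isometry of $\s^2$, $G$ is the covering map of $\overline\Omega$ in a stereographic coordinate. In particular, it is injective on $\cS/L\Z$.

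The first row of the eigenvector equations gives
\[
\frac{G'}{G}=\frac{2i\mu}{1-\gamma}.
\]
Hence $G(z+L_0)$ is a constant multiple of $G(z)$. Since $m\ge2$ and $G$ is injective, $G$ omits $0$ and $\infty$. So $\gamma\ne1$ on $\cS$ and, after a rotation, $G=e^{-i\sigma-\sigma_0}$ for some $\sigma_0\in\R$. On the real axis $\sigma$ is increasing, so injectivity gives $\sigma(L)=2\pi$. This means that $\vartheta=\pi/m$.

We now have
\[
u=\omega-\varphi=\log\frac{|\gamma|}{|\gamma-1|\cosh(\Im\sigma-\sigma_0)}+\text{const}.
\]
On $\Gamma_2$ the boundary condition reads $u_t=2A$. Near $it_0$ we have $\Re\gamma>1$, so \eqref{ut} and \eqref{height} give $\sigma_0=\frac12\mathcal I(\Lambda)$.

On $\Gamma_1$ the boundary condition is again $u_t=2A$. The reflection $z\mapsto\bar z$ changes the signs of $N$ and $\Im\sigma$, so the same computation gives $\sigma_0=-\frac12\mathcal I(\Lambda)$.

Therefore $\sigma_0=0$ and $\Lambda=\Lambda_0$. By Lemma \ref{period}, $\alpha\in(\alpha_m^-,\alpha_m^+)$, and $(\Omega,u)$ is congruent to the pair in Proposition \ref{model}. This proves Theorem B. \qed

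\medskip
Corollary B follows, since $\alpha_m^+\le1$ for all $m\ge 2$ and $(\alpha_2^-,\alpha_2^+)=(1/\sqrt2,1)$.

\appendix
\section{Technical results: Asymptotic estimates}

\begin{lemma}\label{asym}
In the setting of Section \ref{SectSpectral}, the following hold.
\begin{enumerate}
\item[(a)] For $k\in\mathbb C$ with $|k|\ge1$, we have $T_{12}(z,k^2)=O\big(|k|^3e^{2H|\Re k|}\big)$.
\item[(b)] For $z\in\Gamma_2$ and $k\to+\infty$, we have $T_{12}(z,k^2)=-\frac i2p_1p_2k^3e^{2Hk}+O(k^2e^{2Hk})$.
\item[(c)] For $\lambda=-\kappa^2$ with $\kappa$ large, the equation $\psi''+(q+\lambda)\psi=0$ has solutions $\psi_\pm$ without zeros in $\cS$. Their logarithmic derivatives are $L$-periodic and equal $\pm\kappa+O(1/\kappa)$, uniformly on $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the variables $(\Psi_1,\Psi_2/k)$, which multiplies the $(1,2)$ entry of each matrix by $k$. Then $R_j=ip_jk^2I+O(|k|)$, and along vertical lines
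\[
\partial_t\Psi=(kE+W)\Psi,\qquad E=\begin{pmatrix}0&i\\-i&0\end{pmatrix},\qquad W=\begin{pmatrix}-iv&0\\0&iv\end{pmatrix}.
\]
The matrix $E$ is Hermitian with eigenvalues $\pm1$. So the propagator over a height $s$ is $O(e^{|s\Re k|})$. The heights in \eqref{T} add up to $2H$, which gives (a).

Let $k>0$. Since $W$ anticommutes with $E$,
\[
\int_0^se^{(s-s')kE}\,W\,e^{s'kE}\,ds'=\int_0^se^{(s-2s')kE}\,W\,ds'=O(e^{|s|k}/k).
\]
By Duhamel's formula and Gronwall's inequality, the propagator is $e^{skE}+O(e^{|s|k}/k)$. As $\bar E=-E$, formula \eqref{T} at a point of $\Gamma_2$ becomes $p_1p_2k^4e^{-2HkE}+O(k^3e^{2Hk})$. Its $(1,2)$ entry gives (b).

For (c), write $\psi_\pm'/\psi_\pm=\pm\kappa+\varepsilon$. The equation becomes $\varepsilon'\pm2\kappa\varepsilon=-q-\varepsilon^2$. It is solved by any fixed point of
\[
\varepsilon\longmapsto\mp\int_0^\infty e^{-2\kappa s}\,(q+\varepsilon^2)(z\mp s)\,ds .
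\]
For large $\kappa$, this map is a contraction of the unit ball in the space of $L$-periodic functions that are continuous on $\cS$ and holomorphic inside. Its fixed point is $O(1/\kappa)$.
\end{proof}

\end{document}
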